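\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Theorem C}
\newtheorem*{mainD}{Theorem D}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[One-component Liouville theorems]{Steady Navier--Stokes Flow with Swirl:\\
Vanishing Energy Influx and One-Component Liouville Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a steady Navier--Stokes flow in $\R^3$ that has finite Dirichlet integral and tends to zero at infinity vanishes identically if its swirl circulation $ru_\theta$ is bounded. This settles the bounded-circulation case of the Liouville problem for axisymmetric $D$-solutions. The proof uses no symmetry, and it allows the circulation to grow. For a general $D$-solution it suffices that $u_\theta=O(r^{-3/4})$ or $u_\theta\in L^4$ for a single axis. For an axisymmetric one it suffices that $u_\theta=O(r^{-7/10})$ or $u_\theta\in L^{30/7}$. Nothing further is assumed on the other components. We also obtain triviality when one Cartesian component is $O(|x|^{-\beta})$ with $\beta>7/8$.

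The proofs combine shell estimates, which exclude an influx of energy from infinity, with a virial identity in which the swirl controls the head pressure and the meridional velocity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A viscous fluid in steady motion dissipates energy, and without forces or boundaries that energy can only be supplied from infinity. The Liouville problem asks whether such a supply is possible. A \emph{$D$-solution} is a smooth solution of
\begin{equation}\label{eq:ns}
 -\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0\qquad\text{in }\R^3
\end{equation}
such that $\nabla u\in L^2(\R^3)$ and $u(x)\to0$ as $|x|\to\infty$. The class goes back to Leray \cite{Leray}, and its only member is conjectured to be $u=0$; see \cite[Section~X.9]{Galdi}. The planar analogue is a theorem of Gilbarg--Weinberger \cite{GW}. In three dimensions Galdi proved triviality when $u\in L^{9/2}$ \cite[Theorem~X.9.5]{Galdi}, and further criteria appear in \cite{Chae,ChaeWolf,KTW,Seregin}.

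The problem is open even under axial symmetry, and the difficulty is the swirl. Write $x=(x_h,z)$ and $r=|x_h|$, and let $u_r,u_\theta,u_z$ be the cylindrical components of $u$. The swirl circulation
\[
 \Gamma:=ru_\theta=x_1u_2-x_2u_1
\]
is a smooth function whether or not the flow is symmetric. Axisymmetric $D$-solutions with $\Gamma=0$ vanish, by Koch--Nadirashvili--Seregin--\v Sver\'ak \cite{KNSS} and Korobkov--Pileckas--Russo \cite{KPR}. In an axisymmetric flow $\Gamma$ obeys a maximum principle. Hypotheses such as $\Gamma\to0$ at infinity therefore lead back to the swirl-free case; see Chae--Weng \cite{ChaeWeng}.

The natural hypothesis is that $\Gamma$ is merely bounded. This bound is scale invariant, it is propagated by the axisymmetric evolution, and it is inherited by blow-up limits. The maximum principle alone does not force a bounded $\Gamma$ to vanish. Liouville theorems in this class have accordingly required more: the bound $|u|\le C/r$ on the whole velocity \cite{KNSS}, a $BMO$ stream function \cite{LZ}, or periodicity in $z$ \cite{LRZ}. Another line of work assumes decay of the whole velocity faster than $r^{-2/3}$, or of the whole vorticity faster than $r^{-5/3}$ \cite{Wang,Zhao}; see \cite{CPZ} for a priori decay and Wang--Yang \cite{WY} for recent estimates and criteria. To our knowledge, the following question has remained open.
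\begin{quote}
\itshape
Must an axisymmetric $D$-solution with bounded circulation vanish, when no rate of decay is known for its meridional velocity?
\end{quote}

We show that it must, and that axial symmetry is not needed.

\subsection{Bounded circulation and growth thresholds}

The first result holds in a class that contains all $D$-solutions.

\begin{definition}[Decaying solution]\label{def:decay}
A smooth solution $(u,p)$ of \eqref{eq:ns} is \emph{decaying} if $u\to0$ and $p\to0$ as $|x|\to\infty$, and $u/|x|\in L^2(\R^3)$.
\end{definition}

The pressure of a $D$-solution tends to a constant at infinity \cite[Theorem~X.5.1]{Galdi}, and we normalize this constant to be zero. By Hardy's inequality, every $D$-solution is then decaying.

\begin{mainA}[Bounded circulation]
Let $(u,p)$ be a decaying solution, for instance a $D$-solution. If $\Gamma\in L^\infty(\R^3)$, then $u\equiv0$.
\end{mainA}

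When the Dirichlet integral is finite, the circulation may grow.

\begin{mainB}[The $3/4$ threshold without symmetry]
Let $u$ be a $D$-solution such that
\begin{equation}\label{eq:hypB}
 \liminf_{R\to\infty}R^{1/2}\int_{\R^3}\frac{\Gamma^2}{(R^2+|x|^2)^2}\,dx<\infty .
\end{equation}
Then $u\equiv0$. In particular, $u\equiv0$ if $u_\theta\in L^4(\R^3)$, or if $|u_\theta|\le Cr^{-3/4}$ for $r\ge1$.
\end{mainB}

The axis is arbitrary. For a nonzero $D$-solution, the quantity in \eqref{eq:hypB} would thus have to diverge for every line in $\R^3$. Axial symmetry improves the exponents.

\begin{mainC}[The axisymmetric $7/10$ threshold]
Let $u$ be an axisymmetric $D$-solution, and let $\omega=\nabla\times u$. Then $u\equiv0$ under any one of the following conditions:
\begin{enumerate}
\item $|u_\theta|\le Cr^{-7/10}$ for $r\ge1$;
\item $|\omega_z|\le Cr^{-17/10}$ for $r\ge1$;
\item $u_\theta\in L^{30/7}(\R^3)$.
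\end{enumerate}
\end{mainC}

The same shell estimate also applies to a component in a fixed direction.

\begin{mainD}[One Cartesian component]
Let $u$ be a $D$-solution with $|u_z(x)|\le C(1+|x|)^{-\beta}$ for some $\beta>7/8$. Then $u\equiv0$.
\end{mainD}

A different one-component criterion is due to Vergara-Hermosilla \cite{VH}. It concerns the spherical radial velocity, which is the component that carries energy across spheres. The swirl is tangent to spheres centered on the axis, and it enters our argument through the momentum balance instead.

We do not resolve the unconditional Liouville problem, even in the axisymmetric class. Nor do we treat the merely bounded ancient solutions of \cite{KNSS,LRZ}. The exponents in Theorems B--D are those reached by our estimates and are not claimed to be optimal. Since $7/10>2/3$, Theorem C does not contain the full-velocity criteria of \cite{Wang,Zhao}.

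\subsection{Mechanisms: shell interpolation and a flared weight}

The argument has two parts. Both involve the negative of the head pressure,
\[
 Q:=-p-\tfrac12|u|^2,
\]
which is nonnegative by the classical maximum principle.

\medskip
\paragraph{\textbf{The $3/2$ no-influx mechanism.}}
We take our strategy from Bae--Chen--Kim \cite{BCK}, who prevent the energy of rough axisymmetric Euler flows from escaping to infinity. They bound the cubic flux through a shell by an interpolation inequality in fewer than three variables. At the exponent where the resulting power of the radius disappears, they conclude from tightness of the derivative norm. We apply these steps to energy arriving from infinity. With $\varepsilon(R):=\int_{|x|\ge R}|\nabla^2p|\,dx$, the flux through a suitable surface of size $R$ is at most
\[
 C\,\varepsilon(R)^{1/2}\,R^{-3/2}\int_{B_{4R}}Q\,dx .
\]
In \cite{BCK} the loss of one dimension comes from symmetry. Here it comes from the freedom to choose the surface, as with the good circles of \cite{GW}. Symmetry, when present, removes a second dimension.

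\medskip
\paragraph{\textbf{The flared virial identity.}}
In \cite{BCK} the kinetic energy is given, and the transported scalar supplies the derivative bound. For a $D$-solution the derivative bound is given, and a bound at the level of the energy is missing. We obtain it from $\Gamma$ by testing the momentum equation against
\[
 X=\frac{(x_h,0)}{r^2+g(z)} .
\]
Up to the factor $(r^2+g)^{-2}$, the inertial and pressure terms become
\[
 (ru_r)^2+g'\,ru_r\,u_z+g\,u_z^2+2gQ-\Gamma^2 .
\]
If $(g')^2\le g$, the first four terms form a positive expression. This condition allows the radius $\sqrt g$ of the weight to grow linearly in $|z|$. The weight is then integrable against a bounded $\Gamma^2$.

Combining the sign of $Q$ with virial identities is a known technique; see Frehse--R\r u\v zi\v cka \cite{FR}, and Chae--Constantin \cite{CC} for Beltrami flows. Closest to our argument are the swirl-free identities of Jiu--Xin \cite{JX} and of \cite{KPR}, in which the radial momentum balance is integrated along the whole axial direction. The bound $\nabla^2p\in L^1$ is also used in \cite{KPR}. The new point is that flaring the weight localizes such an identity in $z$ and keeps its sign structure.

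\subsection{Plan of the proof}
Section~\ref{sec:shell} proves two criteria for vanishing energy influx. Section~\ref{sec:virial} establishes the virial estimate and Theorem A. Section~\ref{sec:growth} combines the two to prove Theorems B and C, and Section~\ref{sec:cart} proves Theorem D. Standard facts about the pressure are proved in Appendix~\ref{sec:aux}.

\section{The $3/2$ shell mechanism for vanishing energy influx}\label{sec:shell}

This section reduces the Liouville problem to growth bounds for $Q$ or $p$ in $L^1$. For $1\le\lambda\le R$, set
\[
 \mathcal C(\lambda,R):=\{x:\ \lambda\le r\le2\lambda,\ |z|\le2R\}.
\]

\begin{theorem}[No influx at the exponent $3/2$]\label{thm:shell}
If $u$ is a $D$-solution and
\[
 \liminf_{R\to\infty}R^{-3/2}\int_{B_R}Q\,dx<\infty,
\]
then $u\equiv0$.
\end{theorem}

\begin{theorem}[No influx through axisymmetric shells]\label{thm:axishell}
Let $u$ be an axisymmetric $D$-solution. Suppose that, for some $M<\infty$,
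\begin{equation}\label{eq:axihyp}
 \int_{\mathcal C(\lambda,R)}|p|\,dx\le MR\lambda^{3/5}\qquad\text{for all }1\le\lambda\le R .
\end{equation}
Then $u\equiv0$.
\end{theorem}

\subsection{The pressure and the energy flux}

\begin{lemma}[Pressure bounds]\label{lem:pressure}
For a decaying solution,
\begin{equation}\label{eq:sign}
 Q\ge0,\qquad |p|=-p=Q+\tfrac12|u|^2,\qquad \int_{\R^3}\frac{|p|}{|x|^2}\,dx<\infty .
\end{equation}
For a $D$-solution, $\nabla^2p\in L^1(\R^3)$, so that $\varepsilon(R)\to0$ as $R\to\infty$. Moreover,
\begin{equation}\label{eq:plane}
 \sup_{\{x_k=t\}}|p|\le\int_{\{x_k=t\}}|\nabla^2p|\,dS,\qquad k=1,2,3,\quad t\in\R .
\end{equation}
\end{lemma}

See Appendix~\ref{sec:aux} for the proof. Multiplying \eqref{eq:ns} by $u$ gives the local energy balance
\begin{equation}\label{eq:energy}
 |\nabla u|^2=\nabla\cdot\bigl(\tfrac12\nabla|u|^2+Qu\bigr).
\end{equation}

\begin{lemma}[Reduction to an averaged flux]\label{lem:flux}
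Let $u$ be a $D$-solution. Let $K_s$ denote either the cubes $[-s,s]^3$ or the cylinders $\{r\le s,\ |z|\le s\}$, and set $F(s):=\int_{\partial K_s}Q|u|\,dS$. Then
\begin{equation}\label{eq:flux}
 \|\nabla u\|_2^{4/3}\le\liminf_{R\to\infty}\fint_R^{2R}F(s)^{2/3}\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Put $V(s):=\int_{\partial K_s}|u||\nabla u|\,dS$. Integrating \eqref{eq:energy} over $K_s$ and using subadditivity of $t\mapsto t^{2/3}$, we find
\[
 \Bigl(\int_{K_R}|\nabla u|^2\,dx\Bigr)^{2/3}\le V(s)^{2/3}+F(s)^{2/3},\qquad s\ge R .
\]
In both cases $K_s$ is a sublevel set of a function whose gradient has length one almost everywhere. The coarea formula therefore gives
\[
 \fint_R^{2R}V\,ds=\frac1R\int_{K_{2R}\setminus K_R}|u||\nabla u|\,dx
 \lesssim\Bigl\|\frac u{|x|}\Bigr\|_{L^2(|x|\ge R)}\|\nabla u\|_2\longrightarrow0 .
\]
Average the first inequality over $s\in[R,2R]$, apply Jensen's inequality to the term $V^{2/3}$, and let $R\to\infty$.
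\end{proof}

\subsection{Shells without symmetry}

\begin{proof}[Proof of Theorem~\ref{thm:shell}]
Use the cubes in Lemma~\ref{lem:flux}, and set
\[
 A(s):=\int_{\partial K_s}Q\,dS,\qquad m(s):=\sum_{k=1}^3\int_{\{|x_k|=s\}}|\nabla^2p|\,dS .
\]
By \eqref{eq:sign} and \eqref{eq:plane}, $|u|^2\le2m(s)$ on $\partial K_s$. Hence $F\le(2m)^{1/2}A$. Also $\int_R^{2R}m\,ds\le3\varepsilon(R)$, and $K_{2R}\subset B_{4R}$. H\"older's inequality yields
\[
 \fint_R^{2R}F^{2/3}\,ds
 \lesssim\Bigl(\fint_R^{2R}m\,ds\Bigr)^{1/3}\Bigl(\fint_R^{2R}A\,ds\Bigr)^{2/3}
 \lesssim\varepsilon(R)^{1/3}\Bigl(R^{-3/2}\int_{B_{4R}}Q\,dx\Bigr)^{2/3}.
\]
The last factor is bounded along a sequence $R\to\infty$, while $\varepsilon(R)\to0$. Thus $\nabla u=0$ by \eqref{eq:flux}, and $u=0$ because $u$ tends to zero at infinity.
\end{proof}

\subsection{Axisymmetric shells}

If $u$ is axisymmetric, so is $p$, since $p$ is determined by $\nabla p$ and its limit at infinity.

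\begin{lemma}[Flux through a band]\label{lem:band}
Let $u$ be an axisymmetric $D$-solution. Let $\Sigma\subset\{\lambda\le r\le2\lambda\}$ be the surface obtained by rotating a radial or axial segment of length between $\lambda$ and $4\lambda$ about the axis. With $A:=\int_\Sigma|p|\,dS$ and $B:=\int_\Sigma|\nabla^2p|\,dS$,
\begin{equation}\label{eq:band}
 \Bigl(\int_\Sigma Q|u|\,dS\Bigr)^{2/3}\lesssim\lambda^{-1/3}A^{5/6}B^{1/6}+\lambda^{-2/3}A .
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be the restriction of $p$ to the segment. Since $r\simeq\lambda$, we have $\|f\|_1\lesssim A/\lambda$ and $\|f''\|_1\lesssim B/\lambda$. The embedding $W^{2,1}\hookrightarrow L^\infty$, rescaled to subintervals of length $\ell\le\lambda$, gives $\|f\|_\infty\lesssim\ell^{-1}\|f\|_1+\ell\|f''\|_1$. Optimizing in $\ell$, we obtain
\[
 \sup_\Sigma|p|\lesssim\lambda^{-1}(AB)^{1/2}+\lambda^{-2}A .
\]
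By \eqref{eq:sign}, $\int_\Sigma Q|u|\,dS\le A\,(2\sup_\Sigma|p|)^{1/2}$. Together these bounds give \eqref{eq:band}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:axishell}]
Use the cylinders in Lemma~\ref{lem:flux}, and let $1\le\lambda_0\le R$ be powers of two. For $R\le s\le2R$, the surface $\partial K_s$ is covered by the two discs $\{r\le\lambda_0,\ z=\pm s\}$ and the following bands:
\begin{itemize}
\item the annuli $\{\lambda\le r\le2\lambda,\ z=\pm s\}$, for dyadic $\lambda\in[\lambda_0,R]$;
\item the lateral band $\{r=s,\ |z|\le2R\}$, for which we set $\lambda=R$.
\end{itemize}
As $s$ varies, each band $\Sigma(s)$ sweeps out a subset of $\mathcal C(\lambda,R)\cap\{|x|\ge R\}$. By \eqref{eq:axihyp}, the corresponding quantities in Lemma~\ref{lem:band} satisfy
\[
 \fint_R^{2R}A\,ds\le M\lambda^{3/5},\qquad \fint_R^{2R}B\,ds\le\frac{\varepsilon(R)}R .
\]
Estimate \eqref{eq:band} and H\"older's inequality give
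\[
 \fint_R^{2R}\Bigl(\int_{\Sigma(s)}Q|u|\,dS\Bigr)^{2/3}ds
 \lesssim_M\varepsilon(R)^{1/6}\Bigl(\frac\lambda R\Bigr)^{1/6}+\lambda^{-1/15}.
\]
Both terms sum geometrically in $\lambda$. On the discs we use $Q|u|\lesssim|p|^{3/2}$. Subadditivity of $t\mapsto t^{2/3}$ now yields
\[
 \fint_R^{2R}F^{2/3}\,ds\lesssim_M\varepsilon(R)^{1/6}+\lambda_0^{-1/15}+\lambda_0^{4/3}\sup_{|x|\ge R}|p| .
\]
Letting $R\to\infty$ in \eqref{eq:flux}, we get $\|\nabla u\|_2^{4/3}\lesssim_M\lambda_0^{-1/15}$. Since $\lambda_0$ can be arbitrarily large, $u=0$.
\end{proof}

\section{The flared virial identity and bounded circulation}\label{sec:virial}

We now control $Q$, $u_r$ and $u_z$ by the circulation. No symmetry is used, and $ru_r$ stands for the smooth function $x_1u_1+x_2u_2$. For $\lambda>0$ and $L\ge0$, define
\begin{equation}\label{eq:weight}
 g(z):=\lambda^2+\tfrac14(|z|-L)_+^2,\qquad h(x):=r^2+g(z).
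\end{equation}
Then $g\in C^{1,1}(\R)$, and
\begin{equation}\label{eq:gprop}
 (g')^2\le g,\qquad 0\le g''\le\tfrac12\quad\text{a.e.}
\end{equation}

\begin{theorem}[Control by the swirl]\label{thm:virial}
For every decaying solution and all $\lambda>0$, $L\ge0$,
\begin{equation}\label{eq:virial}
 \int_{\R^3}\frac{\frac14(ru_r)^2+\frac12g\,u_z^2+2gQ}{h^2}\,dx
 \le\int_{\R^3}\frac{\Gamma^2+81}{h^2}\,dx .
\end{equation}
\end{theorem}

\subsection{The multiplier}

\begin{lemma}[Pointwise identities]\label{lem:algebra}
Let $X:=(x_1,x_2,0)/h$. Then
\begin{equation}\label{eq:algebra}
 -(u\otimes u+pI):\nabla X=\frac{(ru_r)^2+g'\,ru_r\,u_z+g\,u_z^2+2gQ-\Gamma^2}{h^2},
\end{equation}
and almost everywhere
\begin{equation}\label{eq:viscous}
 \Delta X=\kappa\,\frac{(x_1,x_2,0)}{h^2}\qquad\text{with }|\kappa|\le9 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla h=(2x_1,2x_2,g')$, we have
\[
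 \nabla\cdot X=\frac2h-\frac{2r^2}{h^2}=\frac{2g}{h^2},\qquad
 (u\otimes u):\nabla X=\frac{u_r^2+u_\theta^2}{h}-\frac{ru_r\,(2ru_r+g'u_z)}{h^2}.
\]
Substitute $-p=Q+\frac12|u|^2$. The left side of \eqref{eq:algebra}, multiplied by $h^2$, becomes
\[
 2gQ+g(u_r^2+u_\theta^2+u_z^2)-(r^2+g)(u_r^2+u_\theta^2)+2r^2u_r^2+g'\,ru_r\,u_z .
\]
The terms $g(u_r^2+u_\theta^2)$ cancel, and \eqref{eq:algebra} follows.

For $i=1,2$ and a function $w(r,z)$, one has $\Delta(x_iw)=x_i\mathcal Lw$, where $\mathcal L:=\partial_r^2+3r^{-1}\partial_r+\partial_z^2$. From $\mathcal Lh=8+g''$ and $|\nabla h|^2=4r^2+(g')^2$ we get
\[
 \mathcal L\frac1h=-\frac{8+g''}{h^2}+\frac{8r^2+2(g')^2}{h^3}
 =-\frac1{h^2}\Bigl(g''+\frac{8g-2(g')^2}{h}\Bigr).
\]
By \eqref{eq:gprop} and $g\le h$, the last bracket lies between $0$ and $9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:virial}]
Equation \eqref{eq:ns} reads $\nabla\cdot(u\otimes u+pI)=\Delta u$. Hence
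\begin{equation}\label{eq:weak}
 -\int(u\otimes u+pI):\nabla Y\,dx=\int u\cdot\Delta Y\,dx
\end{equation}
for every compactly supported $Y\in W^{2,\infty}(\R^3;\R^3)$. Take $Y=\chi(x/n)X$, where $\chi\in C_c^\infty(B_2)$, $0\le\chi\le1$, and $\chi=1$ on $B_1$.

For fixed $\lambda$ and $L$ we have $h\gtrsim(1+|x|)^2$ and $|\nabla h|^2\le4h$. Together with \eqref{eq:viscous}, this gives
\[
 |\nabla Y|\lesssim(1+|x|)^{-2},\qquad|\Delta Y|\lesssim(1+|x|)^{-3},
\]
uniformly in $n\ge1$. Since $|u|^2\le2|p|$, both integrands in \eqref{eq:weak} are dominated by a multiple of $|p|(1+|x|)^{-2}+(1+|x|)^{-4}$. This function is integrable by \eqref{eq:sign}, so \eqref{eq:weak} holds for $Y=X$. Lemma~\ref{lem:algebra} turns it into the identity
\begin{equation}\label{eq:identity}
 \int\frac{(ru_r)^2+g'\,ru_r\,u_z+g\,u_z^2+2gQ}{h^2}\,dx
 =\int\frac{\Gamma^2+\kappa\,ru_r}{h^2}\,dx .
\end{equation}
Each term is separately integrable, by the same domination. Finally, \eqref{eq:gprop} and Young's inequality give
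\[
 |g'\,ru_r\,u_z|\le\tfrac12(ru_r)^2+\tfrac12g\,u_z^2,\qquad
 |\kappa\,ru_r|\le\tfrac14(ru_r)^2+81 .
\]
Inserting these bounds into \eqref{eq:identity} proves \eqref{eq:virial}.
\end{proof}

\subsection{Local bounds and the Liouville theorem}

\begin{corollary}[Balls and long cylinders]\label{cor:local}
Every decaying solution satisfies, for $R>0$,
\begin{equation}\label{eq:ball}
 \int_{B_R}Q\,dx\lesssim R+R^2\int_{\R^3}\frac{\Gamma^2}{(R^2+|x|^2)^2}\,dx .
\end{equation}
If $1\le\lambda\le R$ and $h$ is given by \eqref{eq:weight} with $L=2R$, then
\begin{equation}\label{eq:cyl}
 \int_{\mathcal C(\lambda,R)}|p|\,dx\lesssim\lambda^2\int_{\R^3}\frac{\Gamma^2+1}{h^2}\,dx .
\end{equation}
The implied constants are absolute.
\end{corollary}

\begin{proof}
For \eqref{eq:ball}, take $\lambda=R$ and $L=0$ in \eqref{eq:virial}. Then $h\simeq R^2+|x|^2$ and $\int h^{-2}dx\simeq R^{-1}$, while $g/h^2\gtrsim R^{-2}$ on $B_R$. The claim follows because $Q\ge0$.

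For \eqref{eq:cyl}, note that $g=\lambda^2$ and $r^2\simeq h\simeq\lambda^2$ on $\mathcal C(\lambda,R)$. On this set \eqref{eq:sign} gives
\[
 |p|\lesssim\lambda^2\,\frac{(ru_r)^2+g\,u_z^2+gQ+\Gamma^2}{h^2}.
\]
Integrate and apply \eqref{eq:virial}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Since $\Gamma$ is bounded, \eqref{eq:ball} gives $\int_{B_{2R}}Q\,dx\le CR$. Test \eqref{eq:energy} against $\chi(x/R)$, with $\chi$ as above. This yields
\[
 \int_{B_R}|\nabla u|^2\,dx\lesssim\int_{|x|\ge R}\frac{|u|^2}{|x|^2}\,dx
 +\Bigl(\sup_{|x|\ge R}|u|\Bigr)\frac1R\int_{B_{2R}}Q\,dx .
\]
Both terms on the right tend to zero as $R\to\infty$. Thus $u$ is constant, and the constant is zero.
\end{proof}

\section{Growing circulation and the $3/4$ and $7/10$ thresholds}\label{sec:growth}

We insert Corollary~\ref{cor:local} into the criteria of Section~\ref{sec:shell}. From now on, constants may depend on the solution. A $D$-solution is bounded, so $\Gamma$ is bounded on $\{r\le1\}$.

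\begin{proof}[Proof of Theorem B]
By \eqref{eq:hypB} and \eqref{eq:ball}, the hypothesis of Theorem~\ref{thm:shell} holds. Hence $u=0$.

It remains to check the two sufficient conditions. If $u_\theta\in L^4$, then
\[
 \int\frac{\Gamma^2\,dx}{(R^2+|x|^2)^2}\le\|u_\theta\|_4^2\,\bigl\|(R^2+|x|^2)^{-1}\bigr\|_2\lesssim R^{-1/2}.
\]
If $|u_\theta|\le Cr^{-3/4}$ for $r\ge1$, then $\Gamma^2\lesssim1+|x|^{1/2}$. The same bound follows for $R\ge1$ by scaling.
\end{proof}

\begin{proof}[Proof of Theorem C]
We verify \eqref{eq:axihyp}. Let $1\le\lambda\le R$ and $L=2R$. For $a>3/2$, integrating first in $x_h$ gives
\begin{equation}\label{eq:hint}
 \int_{\R^3}h^{-a}\,dx=\frac\pi{a-1}\int_\R g^{1-a}\,dz
 \lesssim_a(R+\lambda)\lambda^{2-2a}\lesssim R\lambda^{2-2a}.
\end{equation}

Under (1), we have $\Gamma^2+1\lesssim(1+r)^{3/5}\lesssim h^{3/10}$. Estimates \eqref{eq:cyl} and \eqref{eq:hint}, with $a=17/10$, give
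\[
 \int_{\mathcal C(\lambda,R)}|p|\,dx\lesssim\lambda^2\cdot R\lambda^{-7/5}=R\lambda^{3/5}.
\]

Under (2), integrate the axisymmetric identity $\partial_r\Gamma=r\omega_z$ from $r=1$. This gives $|\Gamma|\lesssim r^{3/10}$ for $r\ge1$, which is (1).

Under (3), use $\Gamma^2\le hu_\theta^2$, H\"older's inequality, and \eqref{eq:hint} with $a=15/8$ and $a=2$. Then \eqref{eq:cyl} gives
\[
 \int_{\mathcal C(\lambda,R)}|p|\,dx
 \lesssim\lambda^2\|u_\theta\|_{30/7}^2\|h^{-1}\|_{15/8}+R
 \lesssim R^{8/15}\lambda^{16/15}+R
 =R\lambda^{3/5}\Bigl(\frac\lambda R\Bigr)^{7/15}+R .
\]
The right side is $O(R\lambda^{3/5})$. In each case Theorem~\ref{thm:axishell} gives $u=0$.
\end{proof}

\section{One Cartesian component and the $7/8$ threshold}\label{sec:cart}

For a fixed direction we use an axial multiplier. It controls the pressure in a cube by the flow in a much longer column, so the exponent $3/2$ is reached by iteration. Set
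\[
 N(R):=\int_{[-R,R]^3}|p|\,dx,\qquad P_R:=[-2R,2R]^2\times\R .
\]
Integrating \eqref{eq:plane} in $t$ shows that every $D$-solution satisfies
\begin{equation}\label{eq:column}
 N(R)\le\int_{P_R}|p|\,dx\le16R^2\|\nabla^2p\|_1 .
\end{equation}

\begin{lemma}[Improvement of the growth exponent]\label{lem:iterate}
Let $u$ be a $D$-solution with $|u_z|\lesssim(1+|x|)^{-\beta}$, where $7/8<\beta<1$. Suppose that $N(R)\lesssim R^\nu$ for $R\ge1$, with $3/2\le\nu\le2$. Then $N(R)\lesssim R^{\nu'}$ for $R\ge1$, where
\[
 \nu':=\max\Bigl\{\frac32,\ 2-\frac{2\beta-1}\nu\Bigr\}.
\]
\end{lemma}

\begin{proof}
Fix $\phi\in C_c^\infty((-2,2))$ with $0\le\phi\le1$ and $\phi=1$ on $[-1,1]$, and put $\eta(t):=\int_0^t\phi$. Let $L:=R^{3/2}$ and
\[
 \zeta(x):=\phi(x_1/R)\,\phi(x_2/R)\,\eta(z/R)\,\phi(z/L).
\]
This function is supported in $P_R\cap\{|z|\le2L\}$, and
\[
 |\nabla\zeta|\lesssim R^{-1},\qquad|\Delta\zeta|\lesssim R^{-2},\qquad
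 \partial_z\zeta\ge R^{-1}\mathbf 1_{[-R,R]^3}-CL^{-1}\mathbf 1_{P_R}.
\]
Since $-p=|p|$, the choice $Y=\zeta e_z$ in \eqref{eq:weak} gives
\[
 \int|p|\,\partial_z\zeta\,dx=\int u_z\,u\cdot\nabla\zeta\,dx+\int u_z\Delta\zeta\,dx .
\]
Using \eqref{eq:column} and $|u_z|\lesssim|z|^{-\beta}$, we obtain
\begin{equation}\label{eq:cart}
 N(R)\lesssim\frac{R^3}L+RL^{1-\beta}+\int_{P_R}|u_z||u|\,dx
 \lesssim R^{3/2}+\int_{P_R}|u_z||u|\,dx .
\end{equation}

Split $P_R$ into the pieces $Z\le|z|\le2Z$, with $Z=2^kR$ and $k\ge1$, and the central piece $|z|\le2R$, for which we set $Z=R$. On each piece the $L^2$ norm of $u_z$ is $O(RZ^{1/2-\beta})$. The $L^2$ norm of $u$ there is $O(\min\{R,Z^{\nu/2}\})$, by $|u|^2\le2|p|$, estimate \eqref{eq:column}, and the assumed bound on $N(2Z)$. Therefore
\[
 \int_{P_R}|u_z||u|\,dx\lesssim\sum_ZRZ^{1/2-\beta}\min\{R,Z^{\nu/2}\}\lesssim R^{2-(2\beta-1)/\nu}.
\]
Indeed, the summands increase geometrically up to $Z\simeq R^{2/\nu}$ and decrease geometrically afterwards. Inserting this bound into \eqref{eq:cart} proves the lemma.
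\end{proof}

\begin{proof}[Proof of Theorem D]
We may assume $\beta<1$. By \eqref{eq:column}, the hypothesis of Lemma~\ref{lem:iterate} holds with $\nu=2$. For $3/2\le\nu\le2$,
\[
 \nu-\Bigl(2-\frac{2\beta-1}\nu\Bigr)=\frac{(\nu-1)^2-2(1-\beta)}\nu\ge\beta-\frac78>0 .
\]
Finitely many applications of the lemma therefore give $N(R)\lesssim R^{3/2}$. Since $Q\le|p|$, Theorem~\ref{thm:shell} implies $u=0$.
\end{proof}

\appendix

\section{Auxiliary pressure estimates}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:pressure}]
\emph{Step 1: the sign of $Q$.}
Taking the divergence of \eqref{eq:ns} gives
\[
 -\Delta p=\sum_{i,j}\partial_iu_j\,\partial_ju_i=|\nabla u|^2-|\omega|^2 .
\]
Combining this with \eqref{eq:energy}, we get $-\Delta Q+u\cdot\nabla Q=|\omega|^2\ge0$. Since $Q\to0$ at infinity, the weak minimum principle on large balls yields $Q\ge0$. Hence $p\le0$ and $|p|=Q+\frac12|u|^2$.

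\smallskip
\emph{Step 2: weighted integrability.}
Let $\langle\cdot\rangle_s$ denote the mean over the sphere $|x|=s$, and let $u_n:=u\cdot x/|x|$. The divergence-free field $\Delta u$ has zero flux through every sphere, so $\int_{B_s}x\cdot\Delta u\,dx=0$. The divergence theorem for $(u\otimes u+pI)x$ on $B_s$ then gives
\[
 s^3\langle p+u_n^2\rangle_s=\int_0^st^2\langle3p+|u|^2\rangle_t\,dt .
\]
Differentiating, we find $\frac d{ds}\langle p+u_n^2\rangle_s=s^{-1}\langle|u|^2-3u_n^2\rangle_s$. Integration from infinity and the sign of $p$ give
\[
 \langle|p|\rangle_s\le\langle|u|^2\rangle_s+\int_s^\infty\langle|u|^2\rangle_t\,\frac{dt}t .
\]
Integrating in $s$, we conclude that $\int|p||x|^{-2}dx\le2\int|u|^2|x|^{-2}dx<\infty$.

\smallskip
\emph{Step 3: the Hessian.}
Let $u$ be a $D$-solution. Then $u\in L^6$, so $\tilde p:=\sum_{i,j}\mathcal R_i\mathcal R_j(u_iu_j)\in L^3$, where $\mathcal R_i$ are the Riesz transforms. The function $p-\tilde p$ is harmonic, and its means over large balls tend to zero. Thus $p=\tilde p$.

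The div--curl theorem \cite[Theorem~II.1]{CLMS} states that the scalar product of a curl-free $L^2$ field and a divergence-free $L^2$ field belongs to the Hardy space $\mathcal H^1(\R^3)$. It applies to each term of $-\Delta p=\sum_j\nabla u_j\cdot\partial_ju$. Since the Riesz transforms are bounded on $\mathcal H^1\subset L^1$, we have $\mathcal R_k\mathcal R_l(-\Delta p)\in L^1$. This function and $\partial_k\partial_lp$ have the same Fourier transform away from the origin, so they differ by a polynomial. The polynomial vanishes because $p\in L^3$. Hence $\nabla^2p\in L^1$.

Finally, integrate $\partial_1\partial_2p(\cdot,\cdot,t)$ over $[-a,x_1]\times[-a,x_2]$. As $a\to\infty$, the values of $p$ at three of the corners tend to zero, and the remaining value is $p(x_1,x_2,t)$. This proves \eqref{eq:plane} for $k=3$, and the other two cases are identical.
\end{proof}

\end{document}
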